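\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}_n}
\newcommand{\tQ}{\widetilde{\mathbb{Q}}_n}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\din}{\mathrm{in}}
\newcommand{\dout}{\mathrm{out}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}

\title[FPP conditioned on the upper tail]{The limit shape and the optimal path under upper tail large deviations in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We condition first-passage percolation on $\Z^d$, $d\ge2$, on the event $\rmT(0,nx)>n(\mu(x)+\xi)$, in the regime where this event has probability $\exp(-\Theta(n^d))$. For a class of log-concave weights, including the uniform distribution and the Weibull distributions with exponent $r>d$, we prove a conditional shape theorem: $\rmT(0,n\,\cdot)/n$ converges to a deterministic function, the largest potential of a nonlinear capacity problem. For a subclass containing these Weibull distributions, we also find the scaling limit of the optimal path. It is random: it is a flow line of the current of the capacity problem, chosen according to the flux.
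\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction and Main results}
First-passage percolation (FPP), which goes back to Hammersley and Welsh \cite{HW}, equips the lattice with a random metric. Its two basic objects are the growing ball and the optimal path. On the macroscopic scale the ball is described by the shape theorem, and the optimal path is expected to be a straight segment; see \cite{ADH}. We ask what becomes of these objects when the passage time is conditioned to be unusually large.

The answer depends on the tail of the weights. For tails of order $\exp(-\alpha t^r)$ with $r\le1$, Nakajima \cite{Nak} showed that the cost of the deviation is that of making the $2d$ edges at one endpoint heavy. If $r>d$, or if the weights are bounded, the cost is of order $n^d$ and a macroscopic part of the environment has to change. This paper describes the conditioned model in the second regime.

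Let $d\ge 2$, and let $(\tau_e)$ be independent and identically distributed weights on the nearest-neighbor edges of $\Z^d$. We assume that they take values in an interval $(b_0,b)$ with $0\le b_0<b\le\infty$, on which they have a density
\begin{equation}\label{condA}
f(t)=c_0\exp(-W(t)^q),\qquad\text{with $W\ge0$ convex and $q>d$.}
\end{equation}
Uniform distributions satisfy \eqref{condA}. So do the Weibull distributions $\P(\tau_e>t)=\exp(-\alpha t^r)$ with $r>d$; see Section~\ref{sec:remark}.

For $y,y'\in\R^d$, let $\rmT(y,y')$ be the least total weight of a lattice path from $\lfloor y\rfloor$ to $\lfloor y'\rfloor$. Almost surely it is attained by a unique path, called the optimal path. The time constant $\mu(y)=\lim_n \rmT(0,ny)/n$ exists almost surely and in $L^1$, and $\mu$ is a norm \cite{Kes}.

The limits are expressed through a local cost $I$. Let $B_m=\{0,\dots,m\}^d$, and let $E(B_m)$ be the set of edges with an endpoint in $\{1,\dots,m-1\}^d$. For $p\in\R^d$, let $A_m(p)$ be the event that some $\varphi:B_m\to\R$ satisfies
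\[
\varphi(v)=p\cdot v\ \text{ on }\partial B_m,\qquad |\varphi(v)-\varphi(v')|\le\tau_e\ \text{ for all }e=\{v,v'\}\in E(B_m).
\]
We set
\begin{equation}\label{defI}
I(p)=-\lim_{m\to\infty}m^{-d}\log\P(A_m(p))\in[0,\infty].
\end{equation}
By Lemma~\ref{lem:I} the limit exists and is convex. Fix $x\in\R^d\setminus\{0\}$ and $\xi>0$ such that
\[
\zeta:=\mu(x)+\xi<b|x|_1,
\]
and consider the capacity problem
\begin{equation}\label{cap}
\cR=\inf\Big\{\int_{\R^d}I(\nabla w)\,dy:\ w\in W^{1,q}_{\rm loc}(\R^d),\ w(0)=0,\ w(x)=\zeta\Big\}.
\end{equation}
Since $q>d$, the functions $w$ are taken to be continuous.

\begin{thm}\label{thm:shape}
Assume \eqref{condA}. Then $0<\cR<\infty$, and $\P(\rmT(0,nx)>n\zeta)=\exp(-(\cR+o(1))n^d)$. The problem \eqref{cap} has a pointwise largest minimizer $u$, and for every compact $K\subset\R^d$ and $\e>0$,
\[
\lim_{n\to\infty}\P\Big(\sup_{y\in K}\Big|\frac{\rmT(0,ny)}{n}-u(y)\Big|>\e\ \Big|\ \rmT(0,nx)>n\zeta\Big)=0.
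\]
\end{thm}

Thus the sublevel sets of $u$ replace the dilates of the usual limit shape.

For the optimal path we assume in addition that $(b_0,b)=(0,\infty)$, that $V=-\log f$ is $C^2$, and that for some $r\ge q$ and $c,C>0$,
\begin{equation}\label{condB}
V(t)\ge ct^r-C,\qquad V''(t)\le C(t^{-2}+t^{r-2}),\qquad \E[\tau_e^{-2}]<\infty.
\end{equation}
The Weibull distributions with $r>d$ satisfy this too. Put $r'=r/(r-1)$. A \emph{flow line} of a vector field $j$ is a simple rectifiable curve from $0$ to $x$ with unit tangent $j/|j|$. As is usual for Sobolev fields, we also impose an integrability condition, \eqref{regular} below. With it, distinct flow lines meet only at $0$ and $x$.

\begin{thm}\label{thm:path}
Assume \eqref{condA} and \eqref{condB}.
\begin{enumerate}
\item[(a)] The function $I$ is $C^1$. The current $j=\nabla I(\nabla u)$ has bounded support, belongs to $W^{1,r'}_{\rm loc}(\R^d\setminus\{0,x\})$, and satisfies $\operatorname{div}j=\kappa(\delta_0-\delta_x)$ for some $\kappa>0$.
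\item[(b)] The function $j\cdot\nabla u/(\kappa\zeta)$ is a probability density. If $X$ has this density, then almost surely exactly one flow line $\Gamma_X$ of $j$ passes through $X$.
\item[(c)] Let $\gamma_n$ be the optimal path from $0$ to $\lfloor nx\rfloor$. Conditionally on $\rmT(0,nx)>n\zeta$,
\[
\gamma_n/n\ \longrightarrow\ \Gamma_X\qquad\text{in law, for the Hausdorff distance.}
\]
The expected length of $\Gamma_X$ in a Borel set $U$ is $\kappa^{-1}\int_U|j|\,dy$.
\end{enumerate}
\end{thm}

In particular the law of $\Gamma_X$ has no atoms. The conditioned ball has a deterministic limit, whereas the conditioned optimal path fluctuates on the scale $n$.

\subsection{Related work}
Kesten \cite{Kes} found the speed $n^d$ for bounded weights, and Cranston, Gauthier and Mountford \cite{CGM} studied when it persists for unbounded ones. For Weibull tails with $r\le d$, the rate was computed in \cite{Nak} and by Cosco and Nakajima \cite{CN}. In the latter paper, a discrete $r$-capacity near the endpoints appears through the duality between paths and potentials, which we also use.

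At speed $n^d$, the existence of the rate was proved by Chow and Zhang \cite{CZ} for face-to-face times, and by Basu, Ganguly and Sly \cite{BGS21} for point-to-point times with bounded weights having a continuous density. The proof in \cite{BGS21} is guided by the picture that an atypical limiting metric produces the deviation.

The closest work to Theorem~\ref{thm:shape} is that of Verges \cite{Ver}. For weights bounded away from $0$ and $\infty$, he proved a large deviation principle for the rescaled metric, whose rate is the integral of a local cost. Our formula for $\cR$ is a scalar counterpart of his. Its proof follows the variational principles for random surfaces \cite{CKP,Sh}. Such a principle only confines the conditioned model to a set of minimizers. That set is large, because shortcuts cost nothing at speed $n^d$. The new content of Theorem~\ref{thm:shape} is the convergence to one identified limit.

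The closest work to Theorem~\ref{thm:path} is \cite{BGS19}. There, Basu, Ganguly and Sly used convexity of the conditioning event in directed last-passage percolation to show that the conditioned path does not concentrate near any deterministic curve. To our knowledge, neither a conditional shape theorem nor a limit law for the path was known for FPP at speed $n^d$, for any weight distribution.

We borrow three further techniques. The local modification in Proposition~\ref{prop:direction} is in the manner of van den Berg and Kesten \cite{vdBK}. Sobolev regularity of the current of a degenerate convex problem was used to construct its flow by Brasco, Carlier and Santambrogio \cite{BCS}. The uniqueness argument for flow lines is of the kind used by Caravenna and Crippa \cite{CC}.

\subsection{Remark on the conditions}\label{sec:remark}
If $V=-\log f$ is $C^2$, then \eqref{condA} holds as soon as $V+C>0$ and $(V+C)V''\ge(1-1/q)(V')^2$ for some $C$. For a Weibull distribution, $V(t)=\alpha t^r-(r-1)\log t$ up to a constant. With $q\in(d,r)$, the inequality holds near $0$ and near $\infty$. Since $V''>0$, it holds in between for large $C$. The same reasoning covers the Beta distributions with both parameters at least $1$.

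Convexity is used in an essential way, and we make no claim for general weights. We also do not prove the convergence of $\rmT(ny,ny')/n$ for general pairs $y,y'$.

\subsection{Notation and terminology}\label{sec:notation}
\begin{itemize}
\item Constants $c,C>0$ may change from line to line, and $|\cdot|$ is the Euclidean norm. For a probability measure $\mathbb Q$, we write $\mathbb Q[F]$ for the expectation of $F$.
\item Each edge is oriented as $e=(e_-,e_+)$, with $\vec e=e_+-e_-$ a positive coordinate vector. For a function on vertices, $\nabla\varphi(e)=\varphi(e_+)-\varphi(e_-)$. A vector $p$ is identified with the function $e\mapsto p\cdot\vec e$.
\item Paths are self-avoiding. We put $\gamma(e)=1$, $-1$ or $0$ according as $\gamma$ crosses $e$ forward, backward or not at all.
\item For a lattice cube $B$, $E(B)$ is the set of edges with an endpoint in $B\setminus\partial B$. For $g:E(B)\to\R$, $A_B(g)$ is the event that some $\chi$ vanishing on $\partial B$ satisfies $|\nabla\chi+g|\le\tau$ on $E(B)$. Thus $A_m(p)=A_{B_m}(p)$. This condition is increasing in $\tau$ and convex in $(\tau,g)$.
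\item By Harris' inequality, a measure whose density with respect to $\P$ is increasing stochastically dominates $\P$.
\item We use Pr\'ekopa's theorem, that marginals of log-concave functions are log-concave. We also use the Brunn--Minkowski inequality, that $\mathrm{vol}^{1/N}$ is concave under Minkowski combinations of nonempty convex sets in $\R^N$. See \cite{Ga}.
\item For $q>d$ and a cube $\Lambda$, bounded subsets of $W^{1,q}(\Lambda)$ are relatively compact in $C(\Lambda)$, and their elements are differentiable almost everywhere \cite{EG}.
\item Since $\E e^{-\theta\tau_e}\to0$ as $\theta\to\infty$, a union bound gives $c_1>0$ such that for all $k\ge1$,
\begin{equation}\label{peierls}
\P(\text{some path from $0$ with $k$ edges has weight at most }c_1k)\le e^{-k}.
\end{equation}
\end{itemize}

\section{Proofs}
\subsection{Proof of Theorem~\ref{thm:shape}}
We first show that the conditioned passage time is close to some minimizer. The Brunn--Minkowski inequality then shows that all minimizers coincide where the cost is paid. Elsewhere, Harris' inequality forbids shortcuts, and this selects the largest minimizer.

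Let $A_m(p,\e)$ be the event that some $\varphi:B_m\to\R$ satisfies $|\nabla\varphi|\le\tau$ on all edges of $B_m$ and $|\varphi(v)-p\cdot v|\le\e m$ for all $v\in B_m$. The next lemma is proved in the Appendix.

\begin{lem}\label{lem:I}
\begin{enumerate}
\item[(i)] The limit \eqref{defI} exists. It is finite exactly on $\{|p|_\infty<b\}$, where the convergence is locally uniform. The function $I$ is convex and lower semicontinuous, $I(0)=0$, and $I(p)\ge c|p|^q-C$. Under \eqref{condB}, the last bound holds with $r$ in place of $q$.
\item[(ii)] If $I(p)=0$, then $p\cdot z\le\mu(z)$ for all $z\in\R^d$.
\item[(iii)] For every $p$, $\lim_{\e\to0}\limsup_m m^{-d}\log\P(A_m(p,\e))\le -I(p)$.
\end{enumerate}
\end{lem}

Fix $\Lambda=[-L,L]^d$, with an integer $L$ so large that $\mu>2\zeta$ on $\partial\Lambda$. Put
\[
\Lambda_n=n\Lambda\cap\Z^d,\qquad x_n=\lfloor nx\rfloor,\qquad t=n\zeta .
\]
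Let $\rmT_n(v,v')$ be the passage time restricted to $\Lambda_n$, and write $\rmT_n=\rmT_n(0,x_n)$ and $\Q=\P(\,\cdot\mid \rmT_n>t)$. Let $u_n\in C(\Lambda)$ be the multilinear interpolation of $u_n(v/n)=\rmT_n(0,v)/n$.

There are $\e_n\to0$ such that the increasing event
\[
\cG_n=\{\rmT(v,v')\ge\mu(v'-v)-\e_nn\text{ for all }v,v'\in\Lambda_n\}
\]
has probability tending to one. Indeed, the definition of $\mu$ handles the pairs in a finite grid. The exponential moments give $\rmT(v,v')\le C|v-v'|+\log^2n$ for all $v,v'\in\Lambda_n$ with high probability, which handles the other pairs.

By Harris' inequality, $\Q(\cG_n)\to1$. On $\cG_n$, for large $n$, reaching $\partial\Lambda_n$ from $0$ takes time more than $2t$. Hence $\{\rmT_n>t\}\cap\cG_n\subset\{\rmT(0,nx)>t\}\subset\{\rmT_n>t\}$, and so
\begin{equation}\label{TV}
\frac{\P(\rmT(0,nx)>t)}{\P(\rmT_n>t)}\to1,\qquad \big\|\Q-\P(\,\cdot\mid\rmT(0,nx)>t)\big\|_{\rm TV}\to0.
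\end{equation}

Let $\cE(w)=\int_\Lambda I(\nabla w)$ if $w\in W^{1,q}(\Lambda)$ and $w(0)=0$, and let $\cE=\infty$ on the rest of $C(\Lambda)$. By Lemma~\ref{lem:I}(i), $\cE$ is convex and has compact sublevel sets. Let $\cR_\Lambda$ be its minimum over $\{w(x)\ge\zeta\}$, and let $\cM$ be the compact set of minimizers.

As $\zeta<b|x|_1$, there is $p_*$ with $|p_*|_\infty<b$ and $p_*\cdot x>\zeta$. Hence $\cR_\Lambda<\infty$. By Lemma~\ref{lem:I}(ii), $\cE(w)=0$ forces $w(x)\le\mu(x)$, so $\cR_\Lambda>0$. Since $\cE(\theta w)\le\theta\cE(w)$ for $\theta\in(0,1)$, every $w\in\cM$ has $w(x)=\zeta$.

\medskip
We first bound the probability from below, in a form that will also serve for Theorem~\ref{thm:path}. Given $m$, a \emph{block} is a cube $B=mz+B_m\subset\Lambda_n$ with $z\in\Z^d$. We write $\hat B$ for the convex hull of $B/n$. The sets $E(B)$ are disjoint. The other edges of $\Lambda_n$ are called \emph{wall edges}, and for large $n$ there are at most $Cn^d/m$ of them.

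A \emph{block field} is a function $a$ on edges that equals a vector $a_B$ on each $E(B)$ and vanishes on wall edges. We put $\bar a=\sum_Ba_B\mathbf 1_{\hat B}$. For any function $a$ on the edges of $\Lambda_n$, let
\[
\rmT_n^a=\min_{\gamma:0\to x_n,\ \gamma\subset\Lambda_n}\ \sum_{e\in\gamma}(\tau_e-a_e\gamma(e)).
\]

\begin{prop}\label{prop:lower}
Let $w$ be smooth near $\Lambda$ with $w(x)-w(0)>\zeta$. Let $s\ge0$ satisfy $b':=\sup_\Lambda|\nabla w|_\infty+s<b$. Then, uniformly over block fields with all $|a_B|\le s$,
\[
n^{-d}\log\P(\rmT_n^a\ge t+1)\ge-\int_\Lambda I(\nabla w+\bar a)-o(1)
\]
as $n\to\infty$ and then $m\to\infty$.
\end{prop}
\begin{proof}
Let $w_n(v)=nw(v/n)$ and $g=\nabla w_n+a$, so that $|g|\le b'$. Require $A_B(g)$ in each block that does not contain $x_n$, and require $\tau_e\ge b'$ on all other edges. The functions $\chi$ of the blocks combine into one that vanishes at $0$ and $x_n$. Then $\varphi=w_n+\chi$ satisfies $|\nabla\varphi+a|\le\tau$. Summing along a path gives $\rmT_n^a\ge w_n(x_n)-w_n(0)\ge t+1$ for large $n$.

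The requirements are independent. Those on single edges have total probability at least $\exp(-Cn^d/m)$. For fixed $m$, the function $g\mapsto\log\P(A_B(g))$ is concave by Pr\'ekopa's theorem and finite on $\{|g|_\infty<b\}$. It is therefore uniformly continuous on $\{|g|_\infty\le b'\}$. On $E(B)$, our $g$ is within $Cm/n$ of the vector $\nabla w(y)+a_B$, for every $y\in\hat B$. The locally uniform convergence in Lemma~\ref{lem:I}(i) finishes the proof.
\end{proof}

Take $w\in\cM$. Replace it by $w(\theta\,\cdot)/\theta$ with $\theta<1$ close to $1$, mollify, and take a convex combination with $y\mapsto p_*\cdot y$. By convexity, this produces functions as in Proposition~\ref{prop:lower}, with $s=0$, whose energies exceed $\cR_\Lambda$ by arbitrarily little. Hence
\begin{equation}\label{lower}
\liminf_n n^{-d}\log\P(\rmT_n\ge t+1)\ge-\cR_\Lambda.
\end{equation}

We turn to the bound from above.

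\begin{prop}\label{prop:upper}
We have $n^{-d}\log\P(\rmT_n>t)\to-\cR_\Lambda$. Moreover, $\operatorname{dist}(u_n,\cM)\to0$ in $\Q$-probability, for the uniform norm.
\end{prop}
\begin{proof}
Let $w\in W^{1,q}(\Lambda)$ with $w(0)=0$. We claim that
\begin{equation}\label{local}
\lim_{\delta\to0}\limsup_n n^{-d}\log\P(\|u_n-w\|_\infty\le\delta)\le-\cE(w).
\end{equation}
Fix $M$ and let $F=I(\nabla w)\wedge M$. Let $y$ be an interior point of $\Lambda$ that is both a point of differentiability of $w$ and a Lebesgue point of $F$. By Lemma~\ref{lem:I}(iii), there is $\e_y>0$ such that
\[
\P(A_m(\nabla w(y),\e_y))\le\exp(-(F(y)-1/M)m^d)\quad\text{for large }m.
\]
On every sufficiently small cube centered at $y$, of side $h$ say, $w$ is within $\e_yh/4$ of its tangent plane, and the average of $F$ is at most $F(y)+1/M$. By Vitali's covering theorem, finitely many disjoint closed cubes of this kind carry all but $1/M$ of $\int_\Lambda F$.

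If $\delta$ is small and $\|u_n-w\|_\infty\le\delta$, then in each of these cubes, dilated by $n$, the function $\rmT_n(0,\cdot)$ minus a constant witnesses a translate of $A_m(\nabla w(y),\e_y)$ with $m\ge nh-2$. These events are independent. Letting $M\to\infty$ proves \eqref{local}.

Next, $\int_\Lambda|\nabla u_n|^q\le Cn^{-d}\sum_{e\subset\Lambda_n}\tau_e^q$, and $\E\exp(c\tau_e^q)<\infty$ by \eqref{condA}. So for each $M$, the function $u_n$ lies in a fixed compact subset of $C(\Lambda)$, contained in $W^{1,q}(\Lambda)$, except with probability $e^{-Mn^d}$. With \eqref{local} and a finite cover, this gives
\[
\limsup_nn^{-d}\log\P(u_n\in\mathcal F)\le-\inf_{\mathcal F}\cE\qquad\text{for every closed }\mathcal F\subset C(\Lambda).
\]
On such a compact set, $\rmT_n>t$ implies $u_n(x)\ge\zeta-o(1)$. Apply the bound to $\mathcal F=\{w(x)\ge\zeta-\e,\ \operatorname{dist}(w,\cM)\ge\delta\}$ and let $\e\to0$. By compactness of sublevel sets, the infimum tends to $\cR_\Lambda$ if $\delta=0$, and to a larger value if $\delta>0$. Comparing with \eqref{lower} completes the proof.
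\end{proof}

The next lemma is our substitute for strict convexity.

\begin{lem}\label{lem:BM}
If $I(\frac{p_0+p_1}2)=\frac12(I(p_0)+I(p_1))<\infty$, then $I(p_0)=I(p_1)$.
\end{lem}
\begin{proof}
Let $N=|E(B_m)|\sim dm^d$ and $H=\sum_{e\in E(B_m)}W(\tau_e)^q$. Put
\[
v_m(p,\rho)=c_0\,\mathrm{vol}\big\{\tau\in(b_0,b)^N\cap A_m(p):\ (H/N)^{1/q}\le\rho\big\}^{1/N}.
\]
The conditions in braces are convex in $(\tau,p,\rho)$. By the Brunn--Minkowski inequality, $v_m$ is concave where it is positive. Since $\tau$ has density $c_0^Ne^{-H}$,
\begin{equation}\label{shell}
-N^{-1}\log\P(A_m(p))\le\rho^q-\log v_m(p,\rho)\qquad\text{for all }\rho\ge0.
\end{equation}

If $I(p)<\infty$, some bounded sequence $\rho=\rho(m)$ gives equality up to $o(1)$. Indeed, $\E e^{W(\tau_e)^q/2}<\infty$. So for a large fixed integer $M$ and all large $m$, at least half of $\P(A_m(p))$ comes from $\{H\le MN\}$. One of the sets $\{k-1<H\le k\}$, $0\le k\le MN$, therefore carries a fraction at least $1/(2MN+2)$ of it. We take $\rho^q=k/N$.

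Apply this to $p_0$ and $p_1$, and pass to a subsequence. We obtain $\rho_i\ge0$ and $v_i\in(0,\infty)$ with $I(p_i)/d=\rho_i^q-\log v_i$. By \eqref{shell} and concavity,
\[
\frac1dI\Big(\frac{p_0+p_1}2\Big)\le\Big(\frac{\rho_0+\rho_1}2\Big)^q-\log\frac{v_0+v_1}2 .
\]
The function $\rho^q-\log v$ is strictly convex, so the hypothesis forces $(\rho_0,v_0)=(\rho_1,v_1)$.
\end{proof}

\begin{prop}\label{prop:unique}
The function $\iota=I(\nabla w)$ is the same for all $w\in\cM$. All $w\in\cM$ coincide on the compact set $\mathcal K=\{0\}\cup\operatorname{supp}(\iota\,dy)$.
\end{prop}
\begin{proof}
Let $w_0,w_1\in\cM$. Then $w=(w_0+w_1)/2$ is also a minimizer. So Lemma~\ref{lem:BM} applies to $\nabla w_0,\nabla w_1$ almost everywhere, which gives the first claim.

Put $\Delta=w_1-w_0$ and $\tilde w=(1-\delta\Delta^2)w$. Then $\tilde w(0)=0$, $\tilde w(x)=\zeta$, and
\[
\nabla\tilde w=\theta_+\nabla w_0+\theta_-\nabla w_1,\qquad\theta_\pm=\tfrac12(1-\delta\Delta^2)\pm2\delta\Delta w.
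\]
For small $\delta>0$ we have $\theta_\pm\ge0$. Convexity and $I(0)=0$ give $I(\nabla\tilde w)\le(1-\delta\Delta^2)\iota$. By minimality, $\int\Delta^2\iota=0$. As $\Delta$ is continuous, it vanishes on $\mathcal K$.
\end{proof}

Let $u^\Lambda=\sup_{w\in\cM}w$. We now show that
\begin{equation}\label{boxlimit}
\|u_n-u^\Lambda\|_\infty\to0\quad\text{in $\Q$-probability.}
\end{equation}
Let $\omega$ be a common modulus of continuity for $\cM$. Suppose that $\cG_n$ holds and that $\|u_n-w'\|_\infty\le\delta$ for some $w'\in\cM$. Clearly $u_n\le u^\Lambda+\delta$.

For the opposite bound, take $w\in\cM$ and $v\in\Lambda_n$, and follow the optimal path from $0$ to $v$ in $\Lambda_n$. Let $z_0$ be its last vertex within distance $2\delta n$ of $n\mathcal K$. As long as $z_i\ne v$, let $z_{i+1}$ be the first later vertex at distance at least $\delta n$ from $z_i$, or $v$ if there is none. On $\cG_n$, each step but the last takes time at least $c\delta n$. So there are at most $C/\delta$ steps.

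The segments $[z_i/n,z_{i+1}/n]$ avoid $\mathcal K$, and $I(\nabla w)=0$ almost everywhere off $\mathcal K$. By Lemma~\ref{lem:I}(ii) and $\cG_n$,
\[
w(z_{i+1}/n)-w(z_i/n)\le\mu(z_{i+1}-z_i)/n\le u_n(z_{i+1}/n)-u_n(z_i/n)+\e_n .
\]
Since $w=w'$ on $\mathcal K$, we also have $u_n(z_0/n)\ge w(z_0/n)-\delta-2\omega(2\delta)$. Summing, and taking the supremum over $w$, we get
\[
u_n(v/n)\ge u^\Lambda(v/n)-\delta-2\omega(2\delta)-C\e_n/\delta.
\]
With Proposition~\ref{prop:upper}, this proves \eqref{boxlimit}. It also shows that $u^\Lambda\in\cM$.

It remains to remove the box. By \eqref{TV} and Proposition~\ref{prop:upper}, $\cR_\Lambda$ is the rate of $\P(\rmT(0,nx)>t)$, so it does not depend on $\Lambda$. Given $\Lambda$, take a larger cube $\Lambda'$ with $\mu>1+\max u^\Lambda$ on $\partial\Lambda'$. With conditional probability tending to one, the optimal paths from $0$ to the points of $\Lambda_n$ stay in $\Lambda'_n$. Hence $\rmT(0,n\,\cdot)/n$ converges locally uniformly, in conditional probability, to a function $u$. This function equals $u^{\Lambda'}$ on $\Lambda$ for all large $\Lambda'$.

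It follows that $\int_\Lambda I(\nabla u)\le\cR_{\Lambda'}=\cR_\Lambda$ for every $\Lambda$. On the other hand, each competitor in \eqref{cap} has energy at least $\cR_\Lambda$ in $\Lambda$. So $\cR=\cR_\Lambda$, $u$ is a minimizer, and $I(\nabla u)=0$ almost everywhere outside $\Lambda$. Any other minimizer restricts to a minimizer on each $\Lambda'$, and is therefore at most $u$. \qed

\subsection{Proof of Theorem~\ref{thm:path}}
We now assume \eqref{condB} as well. It implies
\[
f(0+)=0,\qquad |V'(s)|\le C(s^{-1}+s^{r-1}),\qquad \P(\tau_e>s)\ge e^{-C(1+s)^r}.
\]
In particular $I(p)\le C(1+|p|)^r$. By Lemma~\ref{lem:I}(i), $u\in W^{1,r}_{\rm loc}(\R^d)$.

Here is the idea. Integration by parts expresses the mean signed crossing of an edge by the optimal path through a variable $Y_e$ that is defined on every edge. Block averages of $Y_e$ converge to $j$. This identifies the mean current, but the path could still cross a region in one of several directions that average to $j$. We exclude this by showing that optimal paths to nearby vertices have the same direction. Otherwise, a local modification would give the optimal path a positive density of macroscopic corners, which a Lipschitz curve cannot have.

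We begin with a change of variables. Let $G$ be a finite connected subgraph of $\Z^d$, let $S$ be a nonempty set of its vertices, and let $\psi:S\to\R$. Put
\[
\varphi^a_\tau(v)=\min_{z\in S}\ \min_{\gamma:z\to v,\ \gamma\subset G}\Big\{\psi(z)+\sum_{e\in\gamma}(\tau_e-a_e\gamma(e))\Big\}.
\]
Let $\sigma_e=1$ if $\nabla\varphi^0_\tau(e)\ge0$, and $\sigma_e=-1$ otherwise.

\begin{lem}\label{lem:shift}
On $\Omega_a=\{\tau_e>2|a_e|\text{ for all }e\}$, the weights $\tau'_e=\tau_e+\sigma_ea_e$ satisfy $\varphi^a_{\tau'}=\varphi^0_\tau$ and $|\nabla\varphi^0_\tau+a|\le\tau'$. For every measurable $F\ge0$,
\[
\E[F(\tau)]\ge\E\Big[F(\tau')\exp\Big(-\sum_e(V(\tau_e')-V(\tau_e))\Big);\ \Omega_a\Big].
\]
\end{lem}
\begin{proof}
In the definition of $\varphi^a_{\tau'}$, crossing $e$ in the direction $\sigma_e$ costs $\tau_e$. Crossing it in the other direction costs $\tau_e+2\sigma_ea_e>0$. So each step costs at least the increment of $\varphi^0_\tau$. This says that $|\nabla\varphi^0_\tau+a|\le\tau'$, and it implies $\varphi^a_{\tau'}\ge\varphi^0_\tau$. Minimizing paths for $\varphi^0_\tau$ follow the directions $\sigma_e$, so they keep their costs, and equality holds.

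Thus $\tau'$ determines $\sigma$, and hence $\tau$. The map $\tau\mapsto\tau'$ is therefore an injective piecewise translation. It preserves Lebesgue measure, which gives the inequality.
\end{proof}

\begin{lem}\label{lem:smooth}
The gradient $\nabla I$ exists and is locally Lipschitz, and $0\le\nabla^2I(p)\le C(1+|p|)^{r-2}$ almost everywhere.
\end{lem}
\begin{proof}
Use Lemma~\ref{lem:shift} on the graph with edge set $E(B_m)$, with $S$ its vertices in $\partial B_m$, $\psi(z)=p\cdot z$, and $a=\pm h$ for a small vector $h$. On $A'=A_m(p)\cap\Omega_h$ we have $\varphi_\tau^0=\psi$ on $S$, so $\tau'\in A_m(p\pm h)$. Jensen's inequality and \eqref{condB} give
\[
\log\P(A_m(p+h))+\log\P(A_m(p-h))\ge2\log\P(A')-C|h|^2\sum_e\E[\tau_e^{-2}+\tau_e^{r-2}\mid A'].
\]
We have $\P(\tau_e\le2|h|)\le C|h|^2$. So Harris' inequality gives $\log\P(A')\ge\log\P(A_m(p))-C|h|^2m^d$, and also $\E[\tau_e^{-2}\mid A']\le C$. By Jensen's inequality,
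\[
c\sum_e\E[\tau_e^r\mid A']\le\log\frac{\E\exp(c\sum_e\tau_e^r)}{\P(A')}\le C(1+|p|)^rm^d .
\]
Using H\"older's inequality and letting $m\to\infty$, we get
\[
I(p+h)+I(p-h)-2I(p)\le C(1+|p|)^{r-2}|h|^2.
\]
For a convex function this implies the claim.
\end{proof}

Thus $j=\nabla I(\nabla u)$ lies in $L^{r'}(\R^d)$. It vanishes exactly where $I(\nabla u)=0$. So it vanishes outside $\Lambda$, but not almost everywhere. The next lemma is proved in the Appendix.

\begin{lem}\label{lem:sobolev}
We have $j\in W^{1,r'}_{\rm loc}(\R^d\setminus\{0,x\})$.
\end{lem}

Fix a Borel version of $j$. If $F\in W^{1,s}(\R^d)$ with $s>1$, then there is $g\in L^s(\R^d)$ with $|F(y)-F(y')|\le|y-y'|(g(y)+g(y'))$ for $y,y'$ outside a null set \cite{Ha}. Applying this to cutoffs of $j$, we get Borel functions $g_k:\R^d\to[0,\infty]$ in $L^{r'}$ such that
\begin{equation}\label{hajlasz}
|j(y)-j(y')|\le|y-y'|(g_k(y)+g_k(y'))
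\end{equation}
whenever $y\ne y'$ are at distance at least $1/k$ from $\{0,x\}$. The condition that we require of a flow line $\Gamma$ is
\begin{equation}\label{regular}
\int_\Gamma\frac{1+g_k}{|j|}\,ds<\infty\qquad\text{for all }k,
\end{equation}
where $ds$ is arc length.

With the time parameter $\int ds/|j|$, a flow line becomes an absolutely continuous solution of $\dot y=j(y)$, along which each $g_k$ is integrable. By \eqref{hajlasz} and Gronwall's lemma, two flow lines that meet outside $\{0,x\}$ agree, forward and backward, until they reach $\{0,x\}$. Hence they are equal.

\medskip
We now study the optimal path. Until the end of this subsection, all paths lie in $\Lambda_n$, and $\gamma_n$ is the path attaining $\rmT_n$. By \eqref{boxlimit}, $\rmT_n<2t$ with $\Q$-probability tending to one. On this event and $\cG_n$, the path $\gamma_n$ is also optimal in $\Z^d$. By \eqref{TV}, it suffices to study $\gamma_n$ under $\Q$. Define
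\[
Z(a)=\E[(\rmT_n^a-t)_+],\qquad d\tQ=\frac{(\rmT_n-t)_+}{Z(0)}\,d\P,\qquad\lambda_n=\frac{\P(\rmT_n>t)}{Z(0)}.
\]
Since $\rmT_n^a$ is concave in $(\tau,a)$, Pr\'ekopa's theorem shows that $Z$ is log-concave. For every $k$, H\"older's inequality gives
\[
\P(\rmT_n\ge t+1)\le Z(0)\le C_kn\,\P(\rmT_n>t)^{1-1/k}.
\]
Hence $n^{-d}\log Z(0)\to-\cR$.

Let $\sigma_e$ be the signs of Lemma~\ref{lem:shift} for $G=\Lambda_n$, $S=\{0\}$ and $\psi=0$, and put
\[
Y_e=\sigma_eV'(\tau_e).
\]
The density of $\tQ$ is increasing, so $\tQ[\tau_e^{-2}]\le C$. The densities of $\Q$ and $\tQ$ have $L^2(\P)$-norm at most $e^{Cn^d}$. Applying the Jensen and Cauchy--Schwarz inequalities to $\exp(c\sum_e\tau_e^r)$, we obtain
\begin{equation}\label{moments}
\sum_{e\subset\Lambda_n}\Big(\Q[\tau_e^r]+\tQ\big[\tau_e^r+\tau_e^{-2}+|Y_e|^{r'}\big]\Big)\le Cn^d .
\end{equation}

Let $e^\circ$ be the endpoint of $e$ that is reached first from $0$. It is also the endpoint reached first when $e$ is deleted. So $e^\circ$, $\sigma_e$ and the optimal path from $0$ to $e^\circ$ do not depend on $\tau_e$. Moreover $\sigma_e\,\partial\rmT_n/\partial\tau_e=\gamma_n(e)$ almost surely. Integrating by parts in $\tau_e$, we find that
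\begin{equation}\label{ibp}
\tQ[Y_eF]=\lambda_n\Q[\gamma_n(e)F]\qquad\text{for bounded $F$ not depending on $\tau_e$.}
\end{equation}
In particular, the gradient of $\log Z$ at $0$ is $(-\tQ[Y_e])_e$. For a block $B$, let $J_B=\sum_{e\in E(B)}Y_e\vec e$.

\begin{prop}\label{prop:current}
We have
\[
\lim_{m\to\infty}\limsup_{n\to\infty}\sum_B\tQ\Big[\Big|n^{-d}J_B-\int_{\hat B}j\Big|\Big]=0.
\]
\end{prop}
\begin{proof}
We first treat the means. Let $s\in(0,1)$, and let $a$ be a block field with $|a_B|\le s$. By log-concavity,
\[
\sum_Ba_B\cdot\tQ[J_B]\le\log Z(0)-\log Z(a).
\]
Bound $Z(a)\ge\P(\rmT_n^a\ge t+1)$ by Proposition~\ref{prop:lower}, with smooth $w$ tending to $u$ in $W^{1,r}(\Lambda)$. With Lemma~\ref{lem:smooth}, this gives
\[
n^{-d}\sum_Ba_B\cdot\tQ[J_B]\le\int_\Lambda\big(I(\nabla u+\bar a)-I(\nabla u)\big)+o(1)\le\int_\Lambda j\cdot\bar a+Cs^2+o(1),
\]
uniformly in $a$, as $n\to\infty$ and then $m\to\infty$. Maximizing over each $a_B$ and letting $s\to0$, we get $\sum_B|n^{-d}\tQ[J_B]-\int_{\hat B}j|=o(1)$.

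For the fluctuations, we claim that for every deterministic $a$,
\begin{equation}\label{var}
\operatorname{Var}_{\tQ}\Big(\sum_ea_eY_e\Big)\le C\,\Sigma(a),\qquad\Sigma(a):=\sum_ea_e^2\,\tQ[\tau_e^{-2}+\tau_e^{r-2}].
\end{equation}
Keep $n$ fixed. For $s>0$, define $U_s$ and $D_s$ on $\Omega_{sa}$ by
\[
\sum_e\big(V(\tau_e\pm s\sigma_ea_e)-V(\tau_e)\big)=\pm sU_s+D_s .
\]
Then $D_s\ge0$. Put $F_s=e^{-D_s}\mathbf 1_{\Omega_{sa}}$. As $s\to0$, we have $U_s\to\sum a_eY_e$ and $F_s\to1$ pointwise. By \eqref{condB} and Markov's inequality, $\tQ[F_s]\ge1-Cs^2\Sigma(a)$.

Let primes denote an independent copy. Log-concavity and Lemma~\ref{lem:shift} give
\begin{align*}
1\ge\frac{Z(sa)Z(-sa)}{Z(0)^2}&\ge\tQ[e^{-sU_s}F_s]\,\tQ[e^{sU_s}F_s]
=\tQ^{\otimes2}[\cosh(s(U_s-U_s'))F_sF_s']\\
&\ge1-2Cs^2\Sigma(a)+\frac{s^2}2\,\tQ^{\otimes2}[(U_s-U_s')^2F_sF_s'].
\end{align*}
Fatou's lemma yields \eqref{var}. By \eqref{var}, \eqref{moments} and the Cauchy--Schwarz inequality, $\sum_B\tQ[|J_B-\tQ[J_B]|]\le Cn^dm^{-d/2}$.
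\end{proof}

By \eqref{moments} and H\"older's inequality, the wall edges are negligible:
\begin{equation}\label{wall}
\sum_{e\text{ wall edge}}\tQ[|Y_e|]\le Cn^dm^{-1/r}.
\end{equation}

Write $\gamma_n=(v_0,\dots,v_{N_n})$. Put $v_k=0$ for $k<0$ and $v_k=x_n$ for $k>N_n$. Let $\eta_n:\R\to\Lambda$ be the $1$-Lipschitz linear interpolation of $\eta_n(k/n)=v_k/n$. Morrey's inequality and \eqref{moments} give $\Q[(\rmT_n/n)^r]\le C$. The bound \eqref{peierls} holds under $\Q$ by Harris' inequality. Together they give $\Q[(N_n/n)^2]\le C$.

So every subsequence has a further subsequence along which $(\eta_n,N_n/n)$ converges in law, for the uniform topology. We fix such a subsequence. Let $\eta$ be the limit curve and $\mathbf E$ its expectation. The curve $\eta$ is Lipschitz, and $\dot\eta$ vanishes outside an interval of integrable length.

By $\cG_n$ and \eqref{boxlimit},
\[
u^\Lambda(\eta(s'))-u^\Lambda(\eta(s))\ge\mu(\eta(s')-\eta(s))\qquad\text{for }s<s'.
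\]
Hence $\eta$ is constant between any two visits to the same point. It thus traces a simple rectifiable curve $\Gamma$ from $0$ to $x$.

For a continuous vector field $\Psi$, \eqref{ibp}, \eqref{wall} and Proposition~\ref{prop:current} give
\[
\lambda_nn^{1-d}\,\Q\Big[\frac1n\sum_e\gamma_n(e)\,\vec e\cdot\Psi(e_-/n)\Big]\to\int j\cdot\Psi .
\]
Taking $\Psi\equiv x$ shows that $\lambda_nn^{1-d}$ converges to $\kappa:=|x|^{-2}\int j\cdot x\ge0$. Therefore
\begin{equation}\label{meancurrent}
\kappa\,\mathbf E\int_\Gamma\Psi\cdot d\Gamma=\int j\cdot\Psi .
\end{equation}
Since $j\not\equiv0$, we have $\kappa>0$. Taking $\Psi$ to be a gradient gives $\operatorname{div}j=\kappa(\delta_0-\delta_x)$. This completes part (a).

\medskip
We next show that there is no cancellation in \eqref{meancurrent}. Fix $\rho,\delta>0$ and let $\ell=\lfloor\rho n\rfloor$. Let $\din(v)$ be the displacement over the last $\ell$ steps of the optimal path from $0$ to $v$, divided by $\ell$. Let $\dout(v)$ be the displacement over the first $\ell$ steps of the optimal path from $v$ to $x_n$, divided by $\ell$. If a path has fewer steps, we use all of it.

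A block $B$ is \emph{active} if $\lambda_n\Q(e\in\gamma_n)\ge\delta$ for some $e\in E(B)$. This is a deterministic property. A block $B$ is \emph{bad} if $|\din(v)-\dout(z)|>\delta$ for some $v,z\in B$.

\begin{prop}\label{prop:direction}
For fixed $m$ and $\delta$, along the chosen subsequence,
\[
\lim_{\rho\to0}\limsup_n\ n^{-d}\sum_{B\text{ \rm active}}\tQ(B\text{ \rm is bad})=0 .
\]
\end{prop}
\begin{proof}
\emph{Step 1: active blocks lie on nearly optimal paths.}
For a nonempty family $\mathcal C$ of paths from $0$ to $x_n$, let $\rmT_{\mathcal C}$ be its least weight. The function
\[
s\mapsto\E[(\min(\rmT_n,\rmT_{\mathcal C}-s)-t)_+]
\]
is log-concave, and its right derivative at $0$ is $-\P(\rmT_n>t,\gamma_n\in\mathcal C)$. So for $s\ge0$ it is at most $Z(0)\exp(-s\lambda_n\Q(\gamma_n\in\mathcal C))$.

Taking for $\mathcal C$ all paths, and $s=1/2$, gives $\tQ(\rmT_n>t+1)\le2e^{-\lambda_n/2}\to0$. Taking the paths through an edge that makes $B$ active gives $\tQ(\rmT_{\mathcal C}\ge\rmT_n+s)\le e^{-\delta s}$.

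\emph{Step 2: a regular event.}
Let $D=B+\{-M_2,\dots,M_2\}^d$. We discard the $O(n^{d-1})$ blocks for which $D$ contains $0$ or $x_n$, or is not contained in $\Lambda_n$. Let $H_B$ be the event that
\begin{enumerate}
\item $t<\rmT_n\le t+1$, and $\rmT_n(0,v)+\rmT_n(z,x_n)\le t+M_1$ for all $v,z\in B$;
\item every path from $B$ to $\partial D$ has weight at least $M_1+1$;
\item the total weight of the edges in $D$ is at most $M_3$;
\item every path starting in $D$ with weight at most $M_3$ has at most $M_4$ edges.
\end{enumerate}
Given $\e>0$, we can choose $M_1,M_2,M_3,M_4$, in this order and independently of $\rho$, so that
\[
\limsup_nn^{-d}\sum_{B\text{ active}}\tQ(H_B^c)\le\e.
\]
For (1), use Step 1, and bound the total weight in $B$ by \eqref{moments} and Markov's inequality. The same bound in $D$ gives (3). Conditions (2) and (4) are increasing, so \eqref{peierls} and Harris' inequality apply to them.

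\emph{Step 3: a bad block creates a corner.}
Call a vertex $v_k$ of $\gamma_n$ a \emph{corner} if $|2v_k-v_{k-\ell}-v_{k+\ell}|>\delta\ell/2$. We claim that for large $n$, with $C$ independent of $\rho$, $n$ and $B$,
\begin{equation}\label{modify}
\tQ(H_B,\ B\text{ is bad})\le C\lambda_n\Q(\gamma_n\text{ has a corner in }D).
\end{equation}
Condition on the weights outside $E(D)$. Let $\rmT'$ be the least weight of a path from $0$ to $x_n$ avoiding $E(D)$, and put $\theta=\min(1,\rmT'-t)$.

Suppose that some choice of the weights on $E(D)$ realizes $H_B$ and makes $B$ bad, with witnesses $v,z$. We call these the old weights, and in this step $\rmT_n$ refers to them. Note that $\theta>0$. Let $v'\in\partial D$ be the vertex from which the optimal path from $0$ to $v$ first uses $E(D)$. Let $z'\in\partial D$ be the vertex at which the optimal path from $z$ to $x_n$ last leaves $E(D)$. Put
\[
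h=t-\rmT_n(0,v')-\rmT_n(z',x_n).
\]
By (1) and (2), $h\ge1$. Since $\rmT_n>t$, we have $h<\rmT_n(v',z')\le M_3$. In particular $v'\ne z'$.

Choose a path $\pi$ from $v'$ to $z'$ through $D\setminus\partial D$. Consider new weights on $E(D)$ for which the total weight $\tau(\pi)$ lies in $(h,h+\theta)$ and all other weights exceed $M_3+1$. The density of $\tau(\pi)$ is bounded below on $[1,M_3+1]$. So such weights have conditional probability at least $c\theta$.

With these weights, follow the old optimal path to $v'$, then $\pi$, then the old optimal path from $z'$. The total weight is $t-h+\tau(\pi)\in(t,t+\theta)$. We check that this is optimal.
\begin{itemize}
\item A path avoiding $E(D)$ has weight at least $\rmT'\ge t+\theta$.
\item A path using $E(D)$ spends at least $\rmT_n-M_3$ before its first visit and after its last visit to $D$. If it uses an edge of $E(D)\setminus\pi$, its weight therefore exceeds $t+1$.
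\item Any other path crosses all of $\pi$. In the forward direction it cannot do better. In the backward direction its weight is at least
\[
\rmT_n(0,z')+\rmT_n(v',x_n)\ge2\rmT_n-(t-h)>t+1.
\]
\end{itemize}
By (3) and (4), the displacements of the new optimal path over the $\ell$ steps before and after $v'$ differ from the old $\ell\,\din(v)$ and $\ell\,\dout(z)$ by at most $2(M_4+|D|)$. So $v'$ is a corner when $n$ is large.

Thus, given such outside weights, the conditional $\P$-probability that the passage time exceeds $t$ and that there is a corner in $D$ is at least $c\theta$. On the other hand, on $H_B$ the density of $\tQ$ is at most $\theta/Z(0)$. Integrating over the outside weights proves \eqref{modify}.

\emph{Step 4: corners are rare.}
Each vertex lies in a bounded number of the cubes $D$. Sum \eqref{modify} over $B$. By $\lambda_nn^{1-d}\to\kappa$ and the uniform integrability of $N_n/n$, the upper limit in $n$ in the proposition is at most
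\[
\e+C\,\mathbf E\,\mathrm{Leb}\{s:\ |2\eta(s)-\eta(s-\rho)-\eta(s+\rho)|\ge\delta\rho/3\}.
\]
Since $\eta$ is differentiable almost everywhere, the expectation tends to $0$ with $\rho$, by dominated convergence. As $\e$ was arbitrary, the proof is complete.
\end{proof}

Let $\Phi:\R^d\to\R^d$ be Lipschitz with $|\Phi|\le1$. As $\din(e^\circ)$ does not depend on $\tau_e$, \eqref{ibp} gives
\begin{equation}\label{test}
n^{-d}\lambda_n\sum_e\Q[\gamma_n(e)\,\vec e\cdot\Phi(\din(e^\circ))]=n^{-d}\sum_e\tQ[Y_e\,\vec e\cdot\Phi(\din(e^\circ))],
\end{equation}
and the two sums agree term by term. The left side converges to
\[
\kappa\,\mathbf E\int\Phi\Big(\frac{\eta(s)-\eta(s-\rho)}\rho\Big)\cdot\dot\eta(s)\,ds.
\]

We bound \eqref{test} from above. The wall edges contribute at most $Cm^{-1/r}$, by \eqref{wall}. The inactive blocks contribute at most $C\delta$, by their definition. In each active block, fix a vertex $z_B$ and replace $\Phi(\din(e^\circ))$ on the right side by $\Phi(\dout(z_B))$. The resulting sum is at most $n^{-d}\sum_B\tQ[|J_B|]$. By \eqref{moments} and H\"older's inequality, the error made is at most
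\[
C\delta\operatorname{Lip}(\Phi)+C\Big(m^dn^{-d}\sum_{B\text{ active}}\tQ(B\text{ is bad})\Big)^{1/r}.
\]
Let $n\to\infty$, then $\rho\to0$, then $m\to\infty$ and $\delta\to0$. Propositions~\ref{prop:current} and~\ref{prop:direction} yield $\kappa\,\mathbf E\int\Phi(\dot\eta)\cdot\dot\eta\,ds\le\int|j|$. Taking $\Phi(y)=y/\max(|y|,\e)$ and letting $\e\to0$, we obtain
\begin{equation}\label{length}
\kappa\,\mathbf E[\mathrm{length}(\Gamma)]\le\int|j|.
\end{equation}

The identity \eqref{meancurrent} extends to bounded Borel $\Psi$. It shows that $\kappa$ times the expected arc length measure of $\Gamma$ dominates $|j|\,dy$. By \eqref{length}, these two measures are equal:
\begin{equation}\label{occupation}
\kappa\,\mathbf E\int_\Gamma F\,ds=\int F\,|j|\,dy\qquad\text{for Borel }F\ge0 .
\end{equation}
Now take $\Psi=\mathbf 1_{\{j\ne0\}}\,j/|j|$ in \eqref{meancurrent}. It follows that, almost surely, the unit tangent of $\Gamma$ equals $j/|j|$ almost everywhere. By \eqref{occupation}, the integral in \eqref{regular} has expectation $\kappa^{-1}\int_{\{j\ne0\}}(1+g_k)<\infty$. Hence $\Gamma$ is almost surely a flow line.

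Finally we identify its law. The gradients of the mollifications of $u$ converge to $\nabla u$ in $L^r(\Lambda)$, and hence in $L^1(|j|\,dy)$. By \eqref{occupation}, we get
\[
\int_\Gamma\nabla u\cdot\frac j{|j|}\,ds=u(x)-u(0)=\zeta\qquad\text{almost surely.}
\]
The integrand is nonnegative, because $p\cdot\nabla I(p)\ge I(p)$. Given $\Gamma$, choose a point $X\in\Gamma$ with law $\zeta^{-1}\nabla u\cdot(j/|j|)\,ds$. By \eqref{occupation}, $X$ has density $j\cdot\nabla u/(\kappa\zeta)$.

At most one flow line passes through a point other than $0$ and $x$. So the conditional law of $\Gamma$ given $X$ is the point mass at $\Gamma_X$. This proves (b). It also shows that the law of $\Gamma$ does not depend on the subsequence. Together with \eqref{occupation}, this proves (c). \qed

\section{Appendix}
\subsection{Proof of Lemma~\ref{lem:I}}
(i) Write $I_m(p)=-m^{-d}\log\P(A_m(p))$. This is convex by Pr\'ekopa's theorem, and $I_m(0)=0$.

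Let $|p|_\infty<b$. Pack $B_k$ with translates $B$ of $B_m$ along the grid $m\Z^d$. Require $A_B(p)$ in each of them, and require $\tau_e\ge|p|_\infty$ on the remaining $O(k^d/m+mk^{d-1})$ edges. Then $A_k(p)$ holds. Hence $\limsup_kI_k(p)\le I_m(p)+C(p)/m$, so the limit exists and is finite. Pointwise convergence of finite convex functions on an open set is locally uniform.

On $A_m(p)$, the average weight of the edges of $E(B_m)$ in direction $i$ is at least $|p_i|$. So $I_m(p)=\infty$ if $|p|_\infty\ge b$. The exponential Markov inequality gives, for all $\theta>0$,
\[
I(p)\ge c|p|_\infty^q-\log\E e^{c\tau_e^q},\qquad I(p)\ge\theta|p|_\infty-\log\E e^{\theta\tau_e}.
\]
Under \eqref{condB}, the first bound holds with $r$ in place of $q$. If $b<\infty$, the second shows that $I(p)\to\infty$ as $|p|_\infty\uparrow b$, since there is no atom at $b$. Thus $I$ is lower semicontinuous.

(ii) Suppose that $p\cdot z>\mu(z)$ for some $z$. We may then choose $z\in\Z^d$ and a cube $D\ni0,z$ such that the passage time from $0$ to $z$ inside $D$ has mean less than $p\cdot z$.

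Replace the weights outside $E(B_m)$ by $|p|_\infty$. With these weights, let $t_v$ be the passage time from $v$ to $v+z$ inside $v+D$. On $A_m(p)$, extend $\varphi$ by $p\cdot v$ outside $B_m$. Summing over all $v$ such that $v+D$ meets $B_m$, we get
\[
\sum_v(t_v-p\cdot z)\ge\sum_v(\varphi(v+z)-\varphi(v)-p\cdot z)=0 .
\]
The terms on the left have a bounded range of dependence and uniformly bounded exponential moments. All but $O(m^{d-1})$ of them have the same negative mean. Split them into a bounded number of independent families and apply the exponential Markov inequality. This gives $\P(A_m(p))\le e^{-cm^d}$ for large $m$, so $I(p)>0$.

(iii) First let $|p|_\infty+\beta<b$ with $\beta>0$. Let $\varphi$ witness $A_m(p,\e)$. Let $\varphi'(v)$ be the median of $\varphi(v)$ and the two numbers $p\cdot v\pm\beta\operatorname{dist}(v,\partial B_m)$. Then $\varphi'=p\cdot v$ on $\partial B_m$, and $|\nabla\varphi'|\le\max(|\nabla\varphi|,|p|_\infty+\beta)$. Also $\varphi'=\varphi$ at distance at least $\e m/\beta$ from $\partial B_m$.

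So $A_m(p)$ holds if, in addition, all weights in this boundary layer exceed $|p|_\infty+\beta$. By Harris' inequality, for large $m$,
\[
\P(A_m(p))\ge\P(A_m(p,\e))\,\P(\tau_e>|p|_\infty+\beta)^{C\e m^d/\beta}.
\]
This proves the claim for such $p$. If $|p|_\infty\ge b$, use $A_m(p,\e)\subset A_m(\theta p,\e)$ for $\theta\in(0,1)$, and let $\theta|p|_\infty\uparrow b$. \qed

\subsection{Proof of Lemma~\ref{lem:sobolev}}
By Lemma~\ref{lem:smooth} and mollification, $\nabla I(p)-\nabla I(p')=H(p-p')$ for a symmetric matrix $H$ with $0\le H\le C(1+|p|+|p'|)^{r-2}$. Write $\Delta_hF=F(\cdot+h)-F$ and $\omega=(1+|\nabla u|+|\nabla u(\cdot+h)|)^{r-2}$. Then
\[
|\Delta_hj|^2\le C\omega\,\Delta_hj\cdot\nabla\Delta_hu .
\]
Since $u$ is a minimizer, $\operatorname{div}j=0$ away from $0$ and $x$. Let $\chi$ be a smooth function with compact support in $\R^d\setminus\{0,x\}$, and let $h$ be small. Testing $\operatorname{div}\Delta_hj=0$ against $\chi^2\Delta_hu$ gives
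\[
\int\frac{\chi^2|\Delta_hj|^2}\omega\le C\int|\chi|\,|\Delta_hj|\,|\nabla\chi|\,|\Delta_hu| .
\]
The left side is finite. Locally, $\omega$ is bounded in $L^{r/(r-2)}$ and $\|\Delta_hu\|_r\le C|h|$. The Cauchy--Schwarz and H\"older inequalities therefore give
\[
\int\frac{\chi^2|\Delta_hj|^2}\omega\le C\int\omega|\nabla\chi|^2|\Delta_hu|^2\le C|h|^2 .
\]
Since $\frac12+\frac{r-2}{2r}=\frac1{r'}$, another use of H\"older's inequality gives $\|\chi\Delta_hj\|_{r'}\le C|h|$. As $r'>1$, the lemma follows. \qed

\end{document}
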